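\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\x}{\mathbf x}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle_r}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The periodic Cauchy problem of the Ward equation]{\bf The periodic Cauchy problem of the Ward equation: linearization and almost periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We integrate the $SU(2)$ Ward equation on a two-dimensional torus, rectangular or Diophantine, for generic smooth data of any size. An Abel map on the spectral curve transforms the equation into countably many copies of the linear wave equation. As a consequence, the generic solution is almost periodic in time in the energy space.

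\tableofcontents

\section{Introduction}

The Ward equation \cite{W88}
\begin{equation}\label{E:Ward}
\partial_t(J^{-1}\partial_tJ)-\partial_x(J^{-1}\partial_xJ)-\partial_y(J^{-1}\partial_yJ)-[J^{-1}\partial_tJ,J^{-1}\partial_yJ]=0,
\end{equation}
for $J$ with values in $SU(2)$, is an integrable modification of the wave map equation in $2+1$ dimensions. Write $a_w=J^{-1}\partial_wJ$, $\xi=\frac{t+y}2$, $\eta=\frac{t-y}2$. The energy $E=\int|a_t|^2+|a_x|^2+|a_y|^2$ is conserved, and it is critical for the scaling. Equation \eqref{E:Ward} reads $\partial_\eta a_\xi=\partial_xa_x$, which is the compatibility condition of
\begin{equation}\label{E:Lax}
L_1\chi=(\lambda\partial_x-\partial_\xi-a_\xi)\chi=0,\qquad
L_2\chi=(\lambda\partial_\eta-\partial_x-a_x)\chi=0.
\end{equation}
Eliminating $\partial_t$ gives the spectral operator $D=-(\lambda L_1+L_2)/2\lambda$, that is,
\begin{equation}\label{E:D}
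D=\db+A,\quad \db=\partial_y-\zeta\partial_x,\quad \zeta=\tfrac12(\lambda-\lambda^{-1}),\quad A=\tfrac12(a_\xi+\lambda^{-1}a_x).
\end{equation}

On the plane, the solitons of \eqref{E:Ward} were found by Ward \cite{W88} and classified by Dai and Terng \cite{DT07}. Villarroel \cite{V90}, Fokas and Ioannidou \cite{FI01}, and Dai, Terng and Uhlenbeck \cite{DTU} linearized the Cauchy problem by inverse scattering for small decaying data. Wu \cite{Wu1}, \cite{Wu2} replaced smallness by a condition on the poles of the eigenfunction. For the local theory with rough data see \cite{Cz}, \cite{BC}.

On a torus nothing escapes to infinity and there are no scattering data. What one expects from integrability is a linear flow on the Jacobian of a spectral curve, and hence almost periodic motion. In one space dimension this was proved for KdV by McKean and Trubowitz \cite{MT}; see \cite{BDGL} for almost periodic backgrounds and \cite{GL} for half-wave maps. Krichever \cite{Kr} developed the periodic spectral theory of the KP-II equation. For \eqref{E:Ward}, Dai and Terng \cite{DT04} constructed explicit doubly periodic solutions, some periodic in time and some homoclinic. We know of no earlier description of the long time behavior of general doubly periodic solutions, even small ones. The spectral problem is not self-adjoint, its resonances are dense on the real axis, and the homoclinic solutions show that some data must be excluded.

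In this paper we carry out the integration for generic data, with no restriction on size. Let $\T=\R^2/\Gamma$ and $\Gamma^*=\{m:\ m\cdot\Gamma\subset2\pi\mathbb Z\}$. We assume throughout that, for some $c,n_0>0$,
\begin{equation}\label{E:dio}
|m_1|\ge c|m|^{-n_0}\quad\text{for all }m\in\Gamma^*\text{ with }m_1\ne0 .
\end{equation}
This holds for $\Gamma=l_1\mathbb Z\times l_2\mathbb Z$, for every lattice with a nonzero vector on the $x$-axis, and for almost every lattice. A \emph{datum} is a pair
\[
(J_0,V)=(J,a_t)|_{t=0}\in C^\infty(\T,SU(2))\times C^\infty(\T,su(2)).
\]
Let $Z$ be the set of $\lambda$ in the upper half plane $\C^+$ for which $D\varphi=0$ has a nonzero $2\Gamma$-periodic solution. Our result on the direct problem is:

\begin{theorem}\label{T:direct}
There is a generic set $\mathfrak R$ of data, each with the following properties.
\begin{itemize}
\item $Z$ is nonempty and discrete in $\C^+$, and
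\begin{equation}\label{E:sum}
\sum_{\lambda\in Z}\im(\lambda-\lambda^{-1})<\infty.
\end{equation}
\item Let $B$ be the Blaschke product with simple zeros at $Z$. There is a smooth map $K:\T\times\C^+\to sl(2,\C)$, holomorphic in $\lambda$, such that
\begin{equation}\label{E:K}
[D,K]=0,\qquad K^2=B(\lambda),\qquad\|K\|\le1 .
\end{equation}
\end{itemize}
\end{theorem}

The set $\mathfrak R$ is given in Definition \ref{D:reg}. The word generic refers to both category and measure:

\begin{definition}\label{D:generic}
Let $(f_n)$ be the real trigonometric orthonormal basis of $L^2(\T,su(2))$, ordered by frequency. A Gaussian field is $V=V_0+\sum c_n\omega_nf_n$, where $V_0$ is smooth, the $c_n>0$ decrease rapidly, and the $\omega_n$ are independent standard normal variables. A set of data is generic if it is a dense $G_\delta$ and contains $(J_0,V)$ almost surely, for every $J_0$ and every Gaussian field $V$.
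\end{definition}

To prove \eqref{E:sum} we realize $Z$ as a set of eigenvalues of an operator which is unitary up to a smoothing error. The bound $\|K\|\le1$ is the main difficulty, because at the real axis the equation $D\varphi=0$ becomes a quasi-periodic system with large coefficients and small divisors. We do not try to reduce that system by iteration. We estimate instead the variation of the Floquet exponents along lines in the space of data, by potential theory.

The \emph{spectral curve} of a datum in $\mathfrak R$ is the smooth connected Riemann surface
\[
\Sigma=\{q=(\lambda,b):\ \lambda\in\C^+,\ b^2=B(\lambda)\},
\]
whose genus may be infinite. For the inverse problem we prove:

\begin{theorem}\label{T:inverse}
Let $J$ be the solution with a datum in $\mathfrak R$. There are a compact set $\mathcal A\subset\mathrm{Hom}(\pi_1(\Sigma),S^1)$ and a continuous map $\Theta:\mathcal A\to U(2)$, depending only on $\Sigma$, such that
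\begin{equation}\label{E:formula}
J=G_0(\eta)\,\diag(\beta_3,\beta_4)\,\Theta(\alpha)\,\diag(\beta_1,\beta_2)^{-1}\,G_\infty(\xi)^{-1}.
\end{equation}
Here $\alpha:\R\times\T\to\mathcal A$, and $\beta_1,\dots,\beta_4$ and all $\alpha(\delta)$, $\delta\in\pi_1(\Sigma)$, are free phases. The maps $G_0,G_\infty:\R\to U(2)$ are continuous and periodic.
\end{theorem}

\begin{definition}
A free phase is a map $e^{i\vartheta}:\R\times\T\to S^1$, where $\vartheta$ is a continuous real function on $\R^3$ with $\Box\vartheta=(\partial_t^2-\partial_x^2-\partial_y^2)\vartheta=0$ in distributions.
\end{definition}

The map $\alpha$ is an Abel map in the sense of Sodin and Yuditskii \cite{SY}, based on the character automorphic functions of Widom \cite{Wi}. The field $K$ plays the part that polynomial Killing fields play for harmonic tori; compare \cite{Hi}. In those theories the Abel map is an affine function of the independent variables. Here it solves the wave equation, as the diagonal solutions of \eqref{E:Ward} suggest.

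Our main result follows from these two theorems and a compactness argument.

\begin{theorem}\label{T:cauchy}
For every datum in the generic set $\mathfrak R$, the solution of \eqref{E:Ward} is smooth on $\R\times\T$, and
\[
t\longmapsto(J(t),\partial_tJ(t))\in H^1(\T)\times L^2(\T)
\]
is almost periodic in the sense of Bohr.
\end{theorem}

In particular the orbit is recurrent and relatively compact in the energy space. The energy carried by frequencies larger than $n$ tends to zero as $n\to\infty$, uniformly in time, so there is no bubbling and no cascade of energy. The conclusion fails for some smooth data; an example closes the paper. We do not treat larger groups or lattices violating \eqref{E:dio}, and we make no claim about higher Sobolev norms.

Section \ref{S:bloch} constructs the Bloch eigenfunctions, Section \ref{S:sum} proves \eqref{E:sum}, and Section \ref{S:generic} completes the proof of Theorem \ref{T:direct}. Theorems \ref{T:inverse} and \ref{T:cauchy} are proved in Sections \ref{S:inverse} and \ref{S:cauchy}.

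\section{Direct problem I: Bloch eigenfunctions}\label{S:bloch}

We write $\x=(x,y)$, $p=(t,\x)$, $\T'=\R^2/2\Gamma$ and $\sigma_3=\diag(1,-1)$. An unmarked integral is a mean over the torus. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm. We write $X=X^s+iX^h$ with $X^s,X^h$ skew-Hermitian. For $\lambda\in\C^+$ put
\[
\rho=\frac{\im\lambda}{|\lambda|},\qquad\tau=\im\zeta=\frac\rho2\big(|\lambda|+|\lambda|^{-1}\big),\qquad\mu=\frac{\lambda-i}{\lambda+i}.
\]
We identify $\C^+$ with the disc $|\mu|<1$. Radial limits and Hardy spaces $\mathcal H^s$ refer to this disc (see \cite{Du}), and $\av u$ is the mean of $u$ over $|\mu|=r$. We use the maximum principle in the form
\begin{equation}\label{E:MP}
u\text{ subharmonic on }\C^+,\quad\liminf_{r\to1}\av{u^+}=0\quad\Longrightarrow\quad u\le0.
\end{equation}
Note that $\av{\rho^{1/2}}\to0$, and that $\av{\log|B|}\to0$ for every Blaschke product $B$.

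With $\mu=e^{i\theta}$ one has $\sin\theta=-2\lambda/(1+\lambda^2)$ and
\begin{equation}\label{E:X}
\sin\theta\,D=\cos\theta\,\partial_x+\sin\theta\,\partial_y+\tfrac12\big(\sin\theta\,a_\xi+(\cos\theta-1)a_x\big).
\end{equation}
Equations \eqref{E:Ward} and \eqref{E:Lax} are invariant under the \emph{reflection}
\begin{equation}\label{E:refl}
J\mapsto J(t,-\x)^{-1},\qquad\chi\mapsto(J\chi)(t,-\x),\qquad\lambda\mapsto-1/\lambda,
\end{equation}
which exchanges $\lambda=0$ and $\lambda=\infty$.

Let $\Pi_c$ be the projection onto constants in $L^2(\T',\C^2)$, and consider the regularized determinant
\[
\Delta={\det}_3\big(1+(A-\Pi_c)(\db+\Pi_c)^{-1}\big).
\]
It is holomorphic in $\lambda\in\C^+$ and in $V\in C(\T,sl(2,\C))$, and its zero set in $\lambda$ is $Z$. Put $(\varphi,\varphi')=\int_{\T'}\det(\varphi,\varphi')$. Since $\tr A=0$, we have $(D\varphi,\varphi')=-(\varphi,D\varphi')$. So the range of $D$ is the annihilator of its kernel. By Lyapunov--Schmidt reduction, a zero of $\Delta$ is simple if and only if $\ker D=\C\varphi$ with $(\varphi,(\partial_\lambda D)\varphi)\ne0$.

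Let $\Lambda=\{i(m_2-\zeta m_1):m\in\Gamma^*\}$, the spectrum of $\db$ on $\T$.

\begin{lemma}\label{L:bloch}
Let $V$ be smooth, possibly complex.

\emph{(a)} If $\lambda\notin Z$, there are $g\in C^\infty(\T,SL(2,\C))$ and $\kappa\notin\frac12\Lambda$ with
\begin{equation}\label{E:g}
Dg=-\kappa g\sigma_3.
\end{equation}
Locally they can be chosen holomorphic in $(\lambda,V)$. They are unique up to exchanging the columns, with $\kappa\mapsto-\kappa$, and multiplying the columns by constants and by $e^{\pm im\cdot\x}$, which shifts $\kappa$ by an element of $\Lambda$. So $N=g\sigma_3g^{-1}$ is defined up to sign. Along a line $V+sf$,
\begin{equation}\label{E:dk}
\partial_s\kappa=-\tfrac14N_f,\qquad N_f:=\int\tr(fN).
\end{equation}

\emph{(b)} Near a simple zero $\lambda_0$ of $\Delta$ we have $DG=GM$, with $G(\x,\lambda)$ and $M(\lambda)$ holomorphic in $\lambda$. Here $G$ is invertible, $G(\x+\gamma)=\pm G(\x)$ for $\gamma\in\Gamma$, $\tr M=0$, and $\det M$ has a simple zero at $\lambda_0$. In particular $N=\pm GMG^{-1}/\sqrt{-\det M}$.
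\end{lemma}

\begin{proof}
The operator $D$ defines a holomorphic bundle of rank two with trivial determinant on the elliptic curve $(\T,\db)$. By Atiyah's classification \cite{At}, it is either $L\oplus L^{-1}$ with $\deg L\ge0$, or the nonsplit extension of $L$ by $L$ with $L^2$ trivial. In the first case the kernel of $D$ on $\T'$ has dimension $4\deg L$ if $\deg L>0$, dimension $2$ if $L^2$ is trivial, and dimension $0$ otherwise. In the second case it has dimension $1$.

So $\lambda\notin Z$ means that the bundle splits, $\deg L=0$, and $L^2$ is nontrivial. Every line bundle of degree zero is given by an operator $\db-\kappa$, with $\kappa$ unique modulo $\Lambda$. This gives \eqref{E:g} and the uniqueness. The numbers $\mp\kappa$ are simple eigenvalues of $D$ on $\T$, so analytic perturbation theory gives the rest of (a).

At a simple zero the bundle is nonsplit. So $DG=GM$ holds at $\lambda_0$ with $M\ne0$ nilpotent, and the columns of $G$ span the generalized kernel of $D$ on $\T'$. Apply the corresponding Riesz projection for nearby $\lambda$ to these columns. This defines $G$ and $M$. Since $\db\det G=(\tr M)\det G$, we have $\tr M\in\Lambda$, so $\tr M=0$ by continuity. Finally, $\det M$ and $\Delta$ vanish to the same order.
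\end{proof}

\begin{definition}
Let $\Pi_0$ be the orthogonal projection of $L^2(\T',\C^2)$ onto $\ker\partial_x$. A datum is nondegenerate if $\Delta(i)\ne0$, all zeros of $\Delta$ in $\C^+$ are simple, and $\Pi_0(2\partial_y+a_\xi)\Pi_0$ is invertible on $\ker\partial_x$, both for the datum and for its reflection.
\end{definition}

The last operator is a $2\times2$ matrix or an ordinary differential operator on a circle, depending on $\Gamma$.

Let $\mathcal F$ be the set of nonzero finite rational combinations of the $f_n$. For $f\in\mathcal F$, the law of a Gaussian field disintegrates into Gaussian laws on the lines parallel to $f$. Hence a Borel set is null if it meets almost every such line in a Lebesgue null set. This applies to the zero set of a nonzero real analytic function on a connected open subset of $C(\T,su(2))$. Indeed, that zero set is covered by countably many sets $\{F=0,\ \partial_fF\ne0\}$, where $F$ is an iterated derivative of the function in directions from $\mathcal F$.

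\begin{lemma}\label{L:nondeg}
The nondegenerate data form a $G_\delta$ set. For every $J_0$ and every Gaussian field $V$, the datum $(J_0,V)$ is almost surely nondegenerate.
\end{lemma}

\begin{proof}
Simplicity of the zeros in a compact set is an open condition, and so are the other conditions. Each of the two invertibility conditions says that a nonzero analytic function of $V$ does not vanish. By Weierstrass preparation and the remark above, it remains to exclude two possibilities. The first is that $\Delta(i)$ vanishes identically in $V$. The second is that the discriminant of a local Weierstrass polynomial of $\Delta$ vanishes identically.

In either case there is an analytic function $\lambda(V)$, on an open subset of $C(\T,su(2))$, along which $\Delta$ vanishes. It is the constant $i$ in the first case and a multiple zero in the second. Shrink the open set so that $\dim\ker D$ is constant, and take a smooth $V$ in it. Differentiating $D\varphi=0$ in the direction $f$ gives
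\[
(\partial_f\lambda)\,(\varphi,(\partial_\lambda D)\varphi)+\tfrac12(\varphi,f\varphi)=0,\qquad\varphi\in\ker D.
\]
The kernel splits into four parity classes under $\Gamma/2\Gamma$. We can choose $\varphi\ne0$, with at most two parity components $\varphi_1,\varphi_2$, so that the first term vanishes for all $f$. This is clear in the first case. In the second, use the criterion for a simple zero if $\dim\ker D=1$, and otherwise take an isotropic vector in the span of two vectors of pure parity.

Then $(\varphi,f\varphi)=0$ for all $\Gamma$-periodic $f$, so $\varphi_1\varphi_1^T+\varphi_2\varphi_2^T=0$. Thus $\varphi_1=\pm i\varphi_2$ at each point. These are holomorphic sections, so one sign holds everywhere. As the parities differ, $\varphi=0$, a contradiction.
\end{proof}

\section{Direct problem II: Summability of the branch points}\label{S:sum}

\begin{lemma}\label{L:sum}
Every nondegenerate datum satisfies \eqref{E:sum}.
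\end{lemma}

\begin{proof}
We work on $\T'$.

\emph{Step 1: An almost unitary operator.} By \eqref{E:X}, $i\sin\theta\,D=\mu T+T_0+\mu^{-1}T^*$. Here $T_0$ is multiplication by a Hermitian matrix, and $T$ is elliptic of order one with scalar principal symbol $z=-\frac12(m_1-im_2)$. Since $i\notin Z$, the operators $T^*$ and $T$ are invertible. Put
\[
\mathcal U=\begin{pmatrix}0&1\\-T^{-1}T^*&-T^{-1}T_0\end{pmatrix},\qquad
\mathcal J=\frac1{2i}\begin{pmatrix}0&T\\-T^*&0\end{pmatrix}.
\]
Then $\mathcal U^*\mathcal J\mathcal U=\mathcal J$. If $D\varphi=0$, then $(\varphi,\mu\varphi)$ is an eigenvector of $\mathcal U$ with eigenvalue $\mu$.

The operator $\mathcal U$ is pseudodifferential of order zero. Its principal symbol does not depend on $\x$ and has the two distinct eigenvalues $\mu_\pm=\pm i|z|/z$. On the corresponding eigenspaces the principal symbol of $\mathcal J$ equals $\pm|z|/2$.

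We decouple the two eigenspaces as in \cite{Ta}. First diagonalize the principal symbol by a Fourier multiplier. An off-diagonal term of order $-k$ is then removed, modulo lower order, by conjugating with $1+Y_k$, where the symbol of $Y_k$ is that term divided by $\pm(\mu_+-\mu_-)$. Summing asymptotically and conjugating $\diag(1,-1)$ back, we get an operator $\mathcal E$ of order zero such that $[\mathcal E,\mathcal U]$ is smoothing and $\mathcal J\mathcal E$ has principal symbol $|z|/2$.

After adding a smoothing operator of finite rank, $\frac12(\mathcal J\mathcal E+\mathcal E^*\mathcal J)$ becomes a positive definite operator $\mathcal G$. Then $\langle\mathcal Gu,u\rangle$ is comparable to $\|u\|^2_{H^{1/2}}$, and
\[
\mathcal R=\mathcal G-\mathcal U^*\mathcal G\mathcal U\quad\text{is smoothing.}
\]

\emph{Step 2: An estimate at $\mu=1$.} Take finitely many distinct $\lambda_j\in Z$, with kernel elements $\varphi_j$. Let $\mathcal V$ be the span of the vectors $(\varphi_j,\mu_j\varphi_j)$. We claim that
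\begin{equation}\label{E:one}
\|u\|_{H^{-n}}\le C\|(1-\mathcal U)u\|_{H^{-1}},\qquad u\in\mathcal V,
\end{equation}
with $n$ and $C$ independent of $\mathcal V$. Let $u=\sum c_j(\varphi_j,\mu_j\varphi_j)$ and $u_k=\sum c_j\lambda_j^k(\lambda_j+i)^{-2}\varphi_j$. Then
\[
(1-\mathcal U)u=2i(u_1+iu_0,\,u_1-iu_0),\qquad u=(u_2+2iu_1-u_0,\,u_2+u_0).
\]
So we must bound $u_2$ by $u_0$ and $u_1$, with a fixed loss of derivatives. The equations $D\varphi_j=0$ give
\[
\partial_xu_{k+2}=(2\partial_y+a_\xi)u_{k+1}+(\partial_x+a_x)u_k.
\]
The case $k=0$ and \eqref{E:dio} bound $(1-\Pi_0)u_2$. Applying $\Pi_0$ to the case $k=1$ then bounds $\Pi_0(2\partial_y+a_\xi)\Pi_0u_2$, hence $\Pi_0u_2$. This proves \eqref{E:one}.

\emph{Step 3: The trace.} Let $(e_k)$ be a $\mathcal G$-orthonormal basis of $\mathcal V$, and let $e_k'=(1-\mathcal U)^{-1}e_k\in\mathcal V$. Since $\im\lambda=\re\frac{1+\mu}{1-\mu}$,
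\[
\sum_j\im\lambda_j=\re\sum_k\langle\mathcal G(1+\mathcal U)e_k',(1-\mathcal U)e_k'\rangle
=\sum_k\langle\mathcal Re_k',e_k'\rangle\le C\sum_k\|e_k\|^2_{H^{-1}}.
\]
The last sum is bounded independently of $\mathcal V$, because the inclusion $H^{1/2}\subset H^{-1}$ is Hilbert--Schmidt in two dimensions. The reflection \eqref{E:refl} gives the same bound for $\sum\im(-1/\lambda_j)$.
\end{proof}

For a nondegenerate datum the Blaschke product $B$ therefore exists. From
\[
\log|B(\lambda)|^{-2}=\sum_j\log\Big(1+\frac{4\im\lambda\,\im\lambda_j}{|\lambda-\lambda_j|^2}\Big)
\]
and its reflection we get
\begin{equation}\label{E:ends}
1-|B(is)|\le C/s,\qquad1-|B(i/s)|\le C/s\qquad\text{for large }s.
\end{equation}
By Lemma \ref{L:bloch}(b), the two-valued functions $N$ and $\sqrt B$ change sign around the same points, and
\[
K=\sqrt B\,N
\]
extends holomorphically to $\C^+$. It is defined up to one global sign, and it satisfies the first two conditions of \eqref{E:K}.

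\begin{definition}\label{D:reg}
$\mathfrak R$ is the set of nondegenerate data with $Z\ne\emptyset$ and $\|K\|\le1$ on $\T\times\C^+$.
\end{definition}

\section{Direct problem III: Boundary behavior for generic data}\label{S:generic}

Let $\lambda\notin Z$, and allow $V$ to be complex. Factor the matrix of \eqref{E:g} as $g=un$, with $u\in SU(2)$ and $n$ upper triangular with diagonal $(e^w,e^{-w})$. Thus $e^w$ is the length of the first column of $g$. By \eqref{E:g}, the matrix
\begin{equation}\label{E:Q}
Q:=-u^{-1}Du=(\db n)n^{-1}+\kappa n\sigma_3n^{-1}
\end{equation}
is upper triangular, with diagonal $(\db w+\kappa)\sigma_3$. Let $\mathcal M\ge0$ be the average of
\begin{equation}\label{E:M}
\frac1\tau\int\Big(2|\db w|^2+\tfrac12|Q_{12}|^2\Big)
\end{equation}
over the two orderings of the columns of $g$. It does not depend on the other choices.

This is a form of Donaldson's functional \cite{Do}. The next lemma is a version of Quillen's curvature formula \cite{Qu}, and we prove it by the Polyakov--Wiegmann identity \cite{PW}.

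\begin{lemma}\label{L:harm}
If $\lambda$ and $V$ depend holomorphically on one complex parameter, then, where $\Delta\ne0$, the function
\[
\mathcal M+\frac{2(\re\kappa)^2}\tau-\frac1\tau\int|A^h|^2
\]
is harmonic in this parameter.
\end{lemma}

\begin{proof}
Put $U=u^{-1}du$ and $Y=dn\,n^{-1}$, so that $dg\,g^{-1}=u(U+Y)u^{-1}$. The form $\tr U^3$ is real, $\tr Y^3=0$, and $d\tr(U\wedge Y)=-\tr(U^2Y+UY^2)$. Hence
\[
\im\tr(dg\,g^{-1})^3=-3\,d\im\tr(U\wedge Y).
\]
Integrate this over $\T$. It shows that the differential of $\im\int\tr(U_xY_y-U_yY_x)$ in the parameter is the imaginary part of a holomorphic $1$-form. So $\im\mathcal S$ is harmonic, where
\[
\mathcal S=\int\tr\big(\partial_xg\,g^{-1}\,\db g\,g^{-1}+2\kappa\sigma_3g^{-1}\partial_xg+U_xY_y-U_yY_x\big).
\]
Expanding, and using \eqref{E:Q} and $\int\partial_xw=0$, we find
\[
\mathcal S=\int\tr\big(U_x(U_y-\zeta U_x)+2U_xQ\big)+2\int\partial_xw\,\db w.
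\]
The first expression for $Q$ in \eqref{E:Q} gives $u^{-1}A^hu=\tau U_x-Q^h$. Therefore
\begin{align*}
\im\mathcal S&=\int\big(\tau|U_x|^2+2\tr(U_xQ^h)-2\tau(\partial_xw)^2\big)\\
&=\frac1\tau\int\big(|A^h|^2-|Q^h|^2-2\tau^2(\partial_xw)^2\big).
\end{align*}
Now use $|Q^h|^2=2(\re\db w+\re\kappa)^2+\frac12|Q_{12}|^2$, $\im\db w=-\tau\partial_xw$ and $\int\db w=0$.
\end{proof}

\begin{corollary}\label{C:W}
For a real datum with $\Delta(i)\ne0$, the function
\[
\mathcal W(\lambda)=\mathcal M(\lambda)+\frac{\im\lambda}{2(1+|\lambda|^2)}\int|a_x|^2
\]
extends to a nonnegative superharmonic function on $\C^+$. Hence $\av{\mathcal W}\le\mathcal W(i)$, and $\mathcal W$ has radial limits almost everywhere, which form a function $\mathcal W_\partial\in L^1(d\theta)$.
\end{corollary}

\begin{proof}
Here $A^h=\frac12\im(1/\lambda)a_x$, so
\[
\frac{|A^h|^2}\tau=\frac12\Big(\frac{\im\lambda}{|\lambda|^2}-\frac{\im\lambda}{1+|\lambda|^2}\Big)|a_x|^2.
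\]
The function $\im\lambda/|\lambda|^2$ is harmonic, and $(\re\kappa)^2/\tau=\sup_{c\in\R}(2c\re\kappa-c^2\tau)$ is subharmonic. So $\mathcal W$ is superharmonic off $Z$. This discrete set is removable because $\mathcal W\ge0$. The radial limits exist by the theorems of Fatou and Littlewood.
\end{proof}

The next estimate is uniform up to the real axis. It takes the place of a small divisor analysis.

\begin{lemma}\label{L:key}
There is a function $0<\ell_0(\lambda)\le C(1+|\zeta|)$, with radial limit $0$ almost everywhere, that has the following property. Let $V$ and $f$ be smooth and $su(2)$-valued, with $\|f\|_{L^2}=1$. Fix $\lambda$, and suppose that $\Delta$ does not vanish identically on the line $V+sf$. Then for every bounded interval $I\subset\R$,
\begin{equation}\label{E:key}
\int_I|N_f|^{1/4}ds\le C\Big(1+\frac{\ell_0}{|I|}\Big)^{1/4}\int_I(1+\mathcal M)^{1/4}ds.
\end{equation}
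The function $\ell_0$ and the constants depend only on $\Gamma$.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Gamma\setminus0$ minimizing $|\gamma_1+\zeta\gamma_2|$, and put $\ell_0=\tau/|\gamma_1+\zeta\gamma_2|$. Minkowski's theorem gives $|\gamma_1+\zeta\gamma_2|^2\le C\tau$, so $\tau\le C\ell_0^2$. Also $\ell_0\le(1+2|\zeta|)/|\gamma|$, and $|\gamma|\to\infty$ when $\lambda$ approaches any real point outside a countable set.

Write $\kappa=i(k_2-\zeta k_1)$ with $k\in\R^2$, and put
\[
\vartheta=k\cdot\gamma=\tau^{-1}\re\big((\gamma_1+\bar\zeta\gamma_2)\kappa\big).
\]
Regard $\vartheta$ as a function of $s\in\C$. Off a discrete set it is locally harmonic, and it is defined up to sign and modulo $2\pi$. By \eqref{E:dk}, $|N_f|=4\ell_0|\nabla\vartheta|$.

Divide $I$ into equal intervals $I'$ whose length $\ell$ lies between $\frac12\min(\ell_0,|I|)$ and $\min(\ell_0,|I|)$. In each one choose $s_0$ with $\Delta\ne0$ at which $(1+\mathcal M)^{1/4}$ is at most its mean over $I'$. By Lemma \ref{L:harm},
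\[
\tau\nabla_s^2\mathcal M=\tfrac12-4|\partial_s\kappa|^2.
\]
So $\tau\mathcal M+\frac18(9\ell^2-|s-s_0|^2)$ extends to a nonnegative superharmonic function on $|s-s_0|<3\ell$, and its Laplacian is at most $-4|\partial_s\kappa|^2$. The Riesz representation at $s_0$ gives
\begin{equation}\label{E:area}
\iint_{|s-s_0|<2\ell}|\nabla\vartheta|^2\le C\ell_0^{-2}\big(\ell^2+\tau\mathcal M(s_0)\big)\le C(1+\mathcal M(s_0)).
\end{equation}

We now pass from the disc to the real line. Rescale so that $s_0=0$ and $\ell=1$. Each of the functions $F=\cos\vartheta$ and $F=|\sin\vartheta|$ is single valued, is bounded by $1$, and satisfies $\nabla^2F\ge-|\nabla\vartheta|^2$. Boundedness makes the exceptional points removable. Testing with a cutoff and using \eqref{E:area}, we see that $\nabla^2F$ has total variation at most $C(1+\mathcal M(s_0))$ on $|s|<\frac32$. On $|s|<\frac54$, $\nabla F$ is therefore the Cauchy transform of such a measure plus a function with the same bound. Kolmogorov's weak type inequality, applied to the balayage of the measure onto a horizontal line, gives
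\[
\int_{-1}^1|\nabla F(s+i\epsilon)|^{1/4}ds\le C(1+\mathcal M(s_0))^{1/4}
\]
for almost all small $\epsilon$. Since $|\nabla\vartheta|\le|\nabla\cos\vartheta|+|\nabla|\sin\vartheta||$ almost everywhere, the same bound holds for $\nabla\vartheta$. By Fatou's lemma it holds at $\epsilon=0$. Undoing the scaling,
\[
\int_{I'}|N_f|^{1/4}ds\le C(\ell_0/\ell)^{1/4}\,\ell\,(1+\mathcal M(s_0))^{1/4}.
\]
Sum over $I'$.
\end{proof}

\begin{lemma}\label{L:comm}
Fix $J_0$, a Gaussian field $V$ and a real $\lambda\ne0$. Almost surely, any two solutions $X\in L^2(\T,su(2))$ of $\db X+[A,X]=0$ commute almost everywhere.
\end{lemma}

\begin{proof}
The operator $\mathrm{ad}\,D=\db+[A,\cdot]$ is skew-adjoint on $L^2(\T,su(2))$. The projection $\Pi$ onto its kernel is the strong limit of $\epsilon(\epsilon+\mathrm{ad}\,D)^{-1}$, so it is measurable in $(\lambda,V)$. Take $f,f',f''\in\mathcal F$, and on a line $V+sf$ put $X(s)=\Pi f'$ and $X'(s)=\Pi f''$. Skew-adjointness gives
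\[
(s-s')\int\tr\big([f,X(s)]X'(s')\big)=0.
\]
By Lusin's theorem, almost every $s$ is a limit of points $s'\ne s$ with $X'(s')\to X'(s)$ in $L^2$. Hence almost surely $\int\tr(f[\Pi f',\Pi f''])=0$ for all $f,f',f''\in\mathcal F$. The lemma follows by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:direct}]
It remains to show that $\mathfrak R$ is generic. Fix $J_0$ and a Gaussian field $V$. By Lemma \ref{L:nondeg}, $K$ is almost surely defined. For $f\in\mathcal F$ put $K_f=\int\tr(fK)$. This function is holomorphic, and $|K_f|=|B|^{1/2}|N_f|$.

\emph{Step 1: Hardy class.} Normalize $f$ in $L^2$. On a typical line parallel to $f$, take a compact interval $I$ on which $\Delta(i)\ne0$. Then $\mathcal W(i)$ is bounded on $I$. By Corollary \ref{C:W}, the bound $\av{|\zeta|^{1/2}}\le C$ and H\"older's inequality, the functions
\begin{equation}\label{E:ui}
(1+\ell_0/|I|)^{1/4}(1+\mathcal W)^{1/4}\big|_{\mu=re^{i\theta}}
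\end{equation}
are bounded in $L^{4/3}(d\theta\,ds)$, uniformly in $r$. So \eqref{E:key} gives $\int_I\av{|K_f|^{1/4}}ds\le C_I$. The integrand increases with $r$. Hence $K_f\in\mathcal H^{1/4}$ almost surely.

\emph{Step 2: Boundary values.} Integrate \eqref{E:key} over any measurable set of angles and let $r\to1$. Use Fatou's lemma on the left. On the right, the functions \eqref{E:ui} are uniformly integrable and converge almost everywhere to $(1+\mathcal W_\partial)^{1/4}$. Since the set of angles and the interval are arbitrary, almost surely
\[
|K_f(e^{i\theta})|\le C\|f\|_{L^2}(1+\mathcal W_\partial(\theta))\quad\text{for a.e. }\theta\text{ and all }f\in\mathcal F.
\]
The right side is integrable. By Smirnov's theorem, $|K_f|$ is bounded by its Poisson integral. Taking the supremum over $f$, we see that $K$ lies in the Hardy space $\mathcal H^1$ with values in $L^2(\T)$. So $K$ has radial limits $K_\partial(\theta)$ in the norm of $L^2(\T)$ for almost every $\theta$, and it is their Poisson integral.

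\emph{Step 3: The bound.} The limits satisfy $\db K_\partial+[A,K_\partial]=0$ and $K_\partial^2=B$, with $|B|=1$. For real $\lambda$, both $K_\partial^s$ and $K_\partial^h$ solve the same linear equation. By Lemma \ref{L:comm} and Fubini's theorem they commute, almost surely and for almost every $\theta$. Thus $K_\partial$ is normal with unimodular eigenvalues, so it is unitary. The Poisson formula gives $\|K\|\le1$.

If $Z=\emptyset$, then $K$ is unitary on $\C^+$, hence independent of $\lambda$. Expanding $[D,K]=0$ in $\lambda$ gives $\partial_xK=0$ and $2\partial_yK+[a_\xi,K]=0$. So $\partial_xa_\xi$ and $\partial_x^2a_\xi$ commute with $K$, and hence with each other. This event is null. We have shown that $(J_0,V)\in\mathfrak R$ almost surely. Since $V_0$ and the size of the $c_n$ are arbitrary, $\mathfrak R$ is dense.

\emph{Step 4: Category.} For a nondegenerate datum, $\|K\|\le1$ is equivalent to
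\[
\liminf_{r\to1}\av{\log\sup\nolimits_\x\|N\|}=0,
\]
where $r$ runs over the radii whose circles miss $Z$. One direction follows from $1\le\|N\|\le|B|^{-1/2}$, and the other from \eqref{E:MP}. For each $k$, the existence of such an $r>1-\frac1k$ with mean less than $\frac1k$ is an open condition on the datum. So is $Z\ne\emptyset$. Hence $\mathfrak R$ is a $G_\delta$.
\end{proof}

\section{Inverse problem: Linearization of the flow}\label{S:inverse}

We first need the solution to exist. We use two known results.
\begin{itemize}
\item (Bohr and Paternain \cite[Theorem 1.3]{BP}, for the Euclidean disc.) Let $\mathbb A(\x,\theta)$ be a smooth matrix function on a closed disc times $S^1$, with Fourier modes $0,\pm1$ in $\theta$. Then $(\cos\theta\,\partial_x+\sin\theta\,\partial_y+\mathbb A)F=0$ has a smooth invertible solution such that $F^{\pm1}$ extend holomorphically to $|\mu|<1$.
\item (\cite[Theorem 8.1.1]{PS}.) A smooth family of positive Hermitian loops can be written as $\Psi^*\Psi$, with $\Psi$ smooth and $\Psi^{\pm1}$ holomorphic in $|\mu|<1$. Each $\Psi$ is unique up to a unitary left factor independent of $\mu$.
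\end{itemize}
The passage from a positive loop to a solution is the usual one; see \cite{DTU}, \cite{Ma}, \cite{Wu1}.

\begin{lemma}\label{L:exist}
Every datum has a unique smooth solution on $\R\times\T$.
\end{lemma}

\begin{proof}
Smooth solutions of a semilinear wave system are unique in cones. So it suffices to solve in $|\x|+|t|<n$ for each $n$. Take $F$ as above for the operator \eqref{E:X} on $|\x|\le n$. The coefficient is skew-Hermitian, so $F^*F=\mathsf v(x\sin\theta-y\cos\theta,\theta)$ for some positive $\mathsf v$. At $\theta=0$ the matrix $F$ is independent of $x$; call it $F_\infty(y)$. At $\theta=\pi$ the matrix $J_0F$ is independent of $x$; call it $F_0(y)$. Factor
\[
\mathsf v(x\sin\theta-y\cos\theta-t,\theta)=\Psi^*\Psi,\qquad\Psi|_{\theta=0}=F_\infty(y+t).
\]
Then $\Psi=F$ at $t=0$.

The left side is annihilated by $\lambda\partial_x-\partial_\xi$ and $\lambda\partial_\eta-\partial_x$. So $(\lambda\partial_x\Psi-\partial_\xi\Psi)\Psi^{-1}$ and $(\lambda\partial_\eta\Psi-\partial_x\Psi)\Psi^{-1}$ are skew-Hermitian for real $\lambda$. They are holomorphic in $\C^+$, and bounded because of the normalization. Hence they are independent of $\lambda$. Evaluating at $\lambda=0$ identifies them with $J^{-1}\partial_\xi J$ and $J^{-1}\partial_xJ$, where $J=F_0(y-t)\Psi^{-1}|_{\theta=\pi}$ is unitary.

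Thus $\Psi$ solves \eqref{E:Lax} and $J$ solves \eqref{E:Ward}. Comparing the two equations $DF=0$ at $t=0$ shows that $J$ has the given datum. Finally $\log\det J$ solves the wave equation with zero data, so $\det J=1$.
\end{proof}

As in \cite{DTU}, eigenfunctions are propagated along timelike lines. Put
\begin{equation}\label{E:R}
\begin{gathered}
R=\frac{\bar\lambda L_2-L_1}{1+|\lambda|^2}=\partial_t+v\cdot\nabla+\frac{a_\xi-\bar\lambda a_x}{1+|\lambda|^2},\\
v=\frac{(-2\re\lambda,\ 1-|\lambda|^2)}{1+|\lambda|^2}.
\end{gathered}
\end{equation}
Let $P(p,\lambda)\in SL(2,\C)$ solve $RP=0$ with $P|_{t=0}=1$. Only the Hermitian part of the coefficient changes norms, so
\begin{equation}\label{E:P}
\log\|P^{\pm1}(t,\x,\lambda)\|\le\rho\,\Big|\int_0^t|a_x(t',\x+(t'-t)v)|\,dt'\Big|.
\end{equation}
Since $[D,R]=0$, a solution of $D\chi_0=0$ at $t=0$ has the unique extension $\chi=P\chi_0(\x-tv)$ which solves \eqref{E:Lax}. If $\chi_0$ is holomorphic in $\lambda$, so is $\chi$, because $\partial_{\bar\lambda}\chi$ solves \eqref{E:Lax} with zero data. The set $Z$ does not depend on $t$.

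From now on the datum is in $\mathfrak R$. Extend $K$ to all times as $PK(\x-tv)P^{-1}$. It is holomorphic in $\lambda$, it commutes with $L_1$ and $L_2$, and $K^2=B$. By \eqref{E:P} and \eqref{E:MP}, the bound $\|K\|\le1$ holds at every $p$.

By Lemma \ref{L:bloch}, near each point of $\Sigma$, branch points included, we can choose $\kappa(q)$ and a nowhere vanishing solution $\chi(p,q)$ of \eqref{E:Lax}, holomorphic in $q$, with
\begin{equation}\label{E:chi}
K\chi=b\chi,\qquad e^{-\kappa y}\chi\ \text{ $\Gamma$-periodic}.
\end{equation}
Two choices differ by a factor $c(q)e^{im_1(x+\lambda\xi+\lambda^{-1}\eta)}$, whose logarithm is affine in $p$.

We now construct the Abel map. Write $q^*=(\lambda,-b)$, and let $\widetilde\Sigma$ be the universal cover. Applying \eqref{E:MP} to $|u(q)|+|u(q^*)|$ gives
\begin{equation}\label{E:MP2}
u\text{ harmonic on }\Sigma,\quad|u|\le C(\rho^{1/2}-\log|b|)\quad\Longrightarrow\quad u=0.
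\end{equation}

\begin{definition}
$\mathcal Y$ is the set of holomorphic maps $\psi:\widetilde\Sigma\to\C^2$ such that $\psi\circ\delta=\alpha_\psi(\delta)\psi$ for a character $\alpha_\psi:\pi_1(\Sigma)\to S^1$, and
\[
|\psi|\le1,\qquad|\det(\psi(q),\psi(q^*))|=|b|.
\]
$\mathcal A$ is the set of all the characters $\alpha_\psi$.
\end{definition}

Each $\psi\in\mathcal Y$ satisfies $|\psi|\ge|b|$. It does not vanish at the branch points either, since $b$ has simple zeros. By Montel's theorem $\mathcal Y$ is compact for locally uniform convergence. The map $\psi\mapsto\alpha_\psi$ is continuous, so $\mathcal A$ is compact.

\begin{lemma}\label{L:abel}
\emph{(a)} If $\psi,\psi'\in\mathcal Y$ have the same character, then $\psi'=S\psi$ with a constant $S\in U(2)$.

\emph{(b)} For each $p$ there is $\psi\in\mathcal Y$ with $K(p,\lambda)\psi=b\psi$. It is unique up to a unimodular constant.
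\end{lemma}

\begin{proof}
(a) For $\lambda\notin Z$ define $S(\lambda)$ by requiring $S\psi=\psi'$ at both points over $\lambda$. It is single valued and holomorphic, and $|\det S|=1$. A matrix whose columns have length at most $1$ and whose determinant has modulus $|b|$ has squared norm at most $1+\sqrt{1-|b|^2}$. So
\[
\|S\|\le\big(1+\sqrt{1-|B|}\big)|B|^{-1/2}.
\]
Hence the points of $Z$ are removable singularities, and \eqref{E:MP} gives $\|S\|\le1$. Thus $S$ is unitary and holomorphic, so it is constant.

(b) The matrix $K+b$ has rank one everywhere on $\Sigma$. Its image is a holomorphic line bundle on an open Riemann surface, so it has a nowhere vanishing section $\varphi$. The kernel of $K+b$ at $q$ is spanned by $\varphi(q^*)$. Put $w=\log|\varphi|$ and $\nu=\log\frac12\|K+b\|$. Then $\log|b|\le\nu\le0$, and $\nu-w(q)-w(q^*)$ is harmonic.

So $w$ is subharmonic, and $w-\nu$ is a superharmonic majorant of it. There is therefore a harmonic $h$ with $w\le h\le w-\nu$. Let $\psi=e^{-h-i\tilde h}\varphi$, with $\tilde h$ a conjugate function on $\widetilde\Sigma$. Then $\nu\le\log|\psi|\le0$.

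The norm of the projection $(K+b)/2b$ is the reciprocal of the sine of the angle between the two eigenlines. Hence
\[
\log|\det(\psi(q),\psi(q^*))|-\log|b|=\log|\psi(q)|+\log|\psi(q^*)|-\nu.
\]
The right side is harmonic and has modulus at most $|\nu|$. It vanishes by \eqref{E:MP2}, so $\psi\in\mathcal Y$. If $\psi'$ is another solution, apply \eqref{E:MP2} to $\log|\psi'|-\log|\psi|$.
\end{proof}

Fix $q_0\in\widetilde\Sigma$. Let $\psi(p,\cdot)$ be the element given by (b) for which $\psi(p,q_0)$ is a positive multiple of $e^{-\kappa y}\chi(p,q_0)$. It is $\Gamma$-periodic, and it is continuous in $p$ by uniqueness and compactness. Let $\alpha(p)$ be its character. Locally in $q$ we can write
\[
\psi=e^{-\Omega}\chi,
\]
where $\Omega(p,q)$ is continuous, and holomorphic in $q$. The linearization rests on the next two lemmas.

\begin{lemma}\label{L:box}
$\int\big|\Box\log|\chi|\big|\le C\rho^{1/2}$, uniformly for $q\in\Sigma$ and bounded $t$.
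\end{lemma}

\begin{proof}
Let $e=\chi/|\chi|$, $\pi=ee^*$ and $c_w=(1-\pi)\partial_we$. The form $\omega=\chi^*d\chi/|\chi|^2$ satisfies $d\omega(\partial_w,\partial_{w'})=2i\im(c_w^*c_{w'})$. By \eqref{E:Lax},
\[
\partial_\xi\log|\chi|=\re(\lambda\omega_x),\qquad\partial_x\log|\chi|=\re(\lambda\omega_\eta),\qquad\lambda c_\eta=c_x+(1-\pi)a_xe.
\]
Since $\Box=\partial_\eta\partial_\xi-\partial_x^2$, it follows that
\begin{equation}\label{E:box}
\big|\Box\log|\chi|\big|=2\im\lambda\,|\im(c_\eta^*c_x)|\le2\rho^2|c_x|^2+2\rho|a_x||c_x|.
\end{equation}
The form $\omega$ is periodic, so $\int\im(c_x^*c_y)=0$. Also $c_y=\zeta c_x-(1-\pi)Ae$. Therefore
\[
\tau\int|c_x|^2=\int\im(c_x^*Ae).
\]
Now $2i\im(c_x^*A^se)=\tr(A^s\partial_x\pi)$, which we integrate by parts, while $|A^h|\le\tau|a_x|$. This gives
\[
\tau\|c_x\|^2_{L^2}\le C(1+|\lambda|^{-1})+C\tau\|c_x\|_{L^2}.
\]
Hence $\|c_x\|_{L^2}^2\le C/\rho$. Insert this in \eqref{E:box}.
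\end{proof}

\begin{lemma}\label{L:wave}
$\Box\Omega(\cdot,q)=0$ for every $q$.
\end{lemma}

\begin{proof}
Take a real test function $\phi$ on $\R^3$ and put $F(q)=\int_{\R^3}\Omega\,\Box\phi\,dp$. This does not depend on the choice of $\chi$, so it is a holomorphic function on $\widetilde\Sigma$. Since $\re\Omega=\log|\chi|-\log|\psi|$, the harmonic function $\re F$ descends to $\Sigma$. By Lemma \ref{L:box} and $|b|\le|\psi|\le1$, it satisfies the hypothesis of \eqref{E:MP2}. So $F$ is an imaginary constant. At $q_0$ the function $\im\Omega$ is affine in $p$, so $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inverse}]
Using the same $\chi$ at $q_0$ and $\delta q_0$, we have
\[
\alpha(p)(\delta)=\exp\big(\Omega(p,q_0)-\Omega(p,\delta q_0)\big).
\]
This is a free phase by Lemma \ref{L:wave}.

We recover $J$ from the limits of $\psi$ at $\lambda=\infty$ and $\lambda=0$. By \eqref{E:sum}, $\Sigma$ consists of two sheets over some half plane $\im\lambda>s_0$. Fix lifts of them to $\widetilde\Sigma$. A holomorphic map $F$ from the unit disc to the closed unit ball satisfies $|F'(0)|^2\le1-|F(0)|^2$. Apply this on the disc $|\lambda-is|<s/2$ and use \eqref{E:ends}. We get $|\partial_\lambda\psi(is)|\le Cs^{-3/2}$ on both sheets, for all $\psi\in\mathcal Y$.

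So the matrix whose columns are the two values of $\psi$ over $is$ converges as $s\to\infty$, uniformly on $\mathcal Y$. Its limit $U_\infty(\psi)$ is unitary. In the same way we get $U_0(\psi)$ as $s\to0$. By Lemma \ref{L:abel}(a) and compactness,
\[
U_0(\psi)^{-1}U_\infty(\psi)=\Theta(\alpha_\psi)
\]
defines a continuous map $\Theta$ on $\mathcal A$.

Now take $\psi=\psi(p,\cdot)$. On the first sheet $K/b\to N_\infty=U_\infty\sigma_3U_\infty^{-1}$ uniformly. Dividing $[L_j,K/b]=0$ by $\lambda$ gives $\partial_xN_\infty=\partial_\eta N_\infty=0$. So $N_\infty$ is a continuous $\Gamma$-periodic function of $\xi$ alone, and it is constant or periodic in $\xi$. Diagonalize it by a continuous unitary $G_\infty(\xi)$ with the same periods. Then $U_\infty=G_\infty(\xi)\diag(\beta_1,\beta_2)$ with continuous $\beta_j:\R\times\T\to S^1$.

We claim that $\beta_1$ is a free phase. Let $G_1(\xi)$ be the first column of $G_\infty$. Near a given $p$ choose a constant vector $e$ with $e^*G_1\ne0$. We have
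\[
\Box=\partial_x(\lambda\partial_\eta-\partial_x)-\partial_\eta(\lambda\partial_x-\partial_\xi).
\]
So \eqref{E:Lax} and Lemma \ref{L:wave} give, on the first sheet and for large $s$,
\[
\Box\log(e^*\psi)=\Box\log(e^*\chi)=\partial_x\frac{e^*a_x\psi}{e^*\psi}-\partial_\eta\frac{e^*a_\xi\psi}{e^*\psi}.
\]
Let $s\to\infty$, in distributions. The right side tends to $e^*(\partial_xa_x-\partial_\eta a_\xi)G_1/e^*G_1=0$. The left side tends to $\Box\log\beta_1$, because $\Box$ annihilates functions of $\xi$. This proves the claim, and $\beta_2$ is treated in the same way.

The reflection \eqref{E:refl} gives likewise $JU_0=G_0(\eta)\diag(\beta_3,\beta_4)$. Formula \eqref{E:formula} is now the identity $J=(JU_0)(U_0^{-1}U_\infty)U_\infty^{-1}$.
\end{proof}

\section{The Cauchy problem: Almost periodicity}\label{S:cauchy}

Let $J$ be the solution with a datum in $\mathfrak R$, and let $E_0$ be its energy.

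\begin{lemma}\label{L:L2}
The map $t\mapsto J(t)$ is almost periodic in $L^2(\T)$.
\end{lemma}

\begin{proof}
The argument of a free phase has the form
\[
\vartheta=m^0\cdot\x+c_0+c_1t+\sum_{m\ne0}\big(c_m^+e^{i|m|t}+c_m^-e^{-i|m|t}\big)e^{im\cdot\x}.
\]
Uniformly for $m\in\Gamma^*\setminus0$,
\begin{equation}\label{E:modes}
|c_m^+|^2+|c_m^-|^2\le C\int_0^1\big|c_m^+e^{i|m|t}+c_m^-e^{-i|m|t}\big|^2dt.
\end{equation}
Since $\vartheta$ is continuous, the coefficients are square summable. So the series converges in $L^2(\T)$ uniformly in $t$, and $e^{i\vartheta}$ is almost periodic in $L^2$. This property is preserved by products of bounded functions and by uniform limits. By the Stone--Weierstrass theorem, $\Theta(\alpha)$ is a uniform limit of linear combinations of the $\alpha(\delta)$. Now use \eqref{E:formula}.
\end{proof}

To reach the energy norm we must show that no energy is lost in weak limits of time translates of $J$. We first bound the Bloch eigenfunctions for all time.

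\begin{lemma}\label{L:frames}
On a small disc in $\C^+\setminus Z$, the matrices $g(t,\x,\lambda)$ of \eqref{E:g} can be chosen holomorphic in $\lambda$, with $\kappa$ independent of $t$, and bounded in $L^k(\T)$ for every $k<\infty$, uniformly in $t\in\R$ and $\lambda$.
\end{lemma}

\begin{proof}
Put $w=\log|e^{-\kappa y}\chi|$ and $h=\re(\Omega-\kappa y)=w-\log|\psi|$. Then $h$ is a periodic solution of the wave equation. For $m\ne0$ and fixed $t$, its Fourier coefficient $\hat h_m$ is a single valued harmonic function on $\Sigma$, and $|\hat h_m-\hat w_m|\le-\log|b|$. Let
\[
\mathcal P_m=\frac\tau{|m_2-\zeta m_1|^2},\qquad\mathcal M_m=\frac{|\hat w_m(q)|^2+|\hat w_m(q^*)|^2}{\mathcal P_m}.
\]
The function $\mathcal P_m$ is harmonic with $\mathcal P_m(i)=|m|^{-2}$, and $\sum_m\mathcal M_m\le\mathcal M$ by \eqref{E:M}. The function $|\hat h_m(q)|+|\hat h_m(q^*)|$ is subharmonic on $\C^+$. So for $q$ in a compact set,
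\[
|\hat h_m(q)|\le C\liminf_{r\to1}\av{(\mathcal M_m\mathcal P_m)^{1/2}}\le\frac C{|m|}\liminf_{r\to1}\av{\mathcal M_m}^{1/2}.
\]
By Corollary \ref{C:W}, $\sum|m|^2|\hat h_m|^2\le C\,\mathcal W(i)$, where $\mathcal W$ is computed at time $t$. This is bounded for $0\le t\le1$. By \eqref{E:modes}, $\nabla h$ is then bounded in $L^2(\T)$ for all $t\in\R$.

Divide $e^{-\kappa y}\chi$ by the exponential of the mean of $\Omega-\kappa y$ over a fundamental domain. The resulting vector $g_1(q)$ is holomorphic in $q$, and $|g_1|=|\psi|\exp(h-\int h)$. It is bounded in every $L^k$ by Trudinger's inequality. The determinant of $(g_1(q),g_1(q^*))$ is constant in $\x$ if we take $\kappa(q^*)=-\kappa(q)$. Taking the mean of its logarithm shows that its modulus is $|b|$. Dividing one column by it gives $g$.
\end{proof}

Let $(t_n)$ be any sequence. By Lemma \ref{L:L2} and Bochner's criterion, along a subsequence
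\begin{equation}\label{E:boch}
J_n=J(t_n+\cdot)\to J_*\quad\text{in }L^\infty(\R;L^2(\T)).
\end{equation}
For solutions of bounded energy, $\partial_t^2J_n$ is bounded in $L^\infty(\R;H^{-2})$. So convergence in $L^2$, locally uniformly in time, implies weak convergence of $(J_n,\partial_tJ_n)$ in $H^1\times L^2$ at each time. The energy is lower semicontinuous under this convergence.

\begin{lemma}\label{L:energy}
$E(J_*(t))\le E(J_*(0))$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Smooth maps are dense in $H^1(\T,SU(2))$ \cite{SU}. So by Lemma \ref{L:exist} there are smooth solutions $\tilde J_n$ whose data converge to those of $J_*$ strongly in $H^1\times L^2$. Along a subsequence they converge in $L^2$, locally uniformly in time, to some $\tilde J$ with $E(\tilde J(t))\le E(J_*(0))$. It suffices to prove $\tilde J=J_*$. We pass to subsequences freely.

\emph{Step 1: Eigenfunctions at $t=0$.} Fix a small disc $\mathcal D\subset\C^+\setminus Z$, and let $g_n=g(t_n)$ be given by Lemma \ref{L:frames}. By \eqref{E:g}, $g_n$ is bounded in $W^{1,k}$ for every $k<2$. Hence $g_n\to g_*$ in every $L^k$ with $k<\infty$, locally uniformly in $\lambda$. The limit has $\det g_*=1$ and $D_*g_*=-\kappa g_*\sigma_3$, where $D_*$ is the operator \eqref{E:D} of $J_*$ at $t=0$.

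The potential of $D_*$ is in $L^2$, so $D_*:W^{1,3/2}\to L^{3/2}$ is Fredholm of index zero. Multiplication by $g_*^{-1}$ takes its generalized eigenfunctions to those of $\db-\kappa\sigma_3$. So $\mp\kappa$ are isolated and algebraically simple eigenvalues.

The operators $\tilde D_n$ of $\tilde J_n$ converge to $D_*$ in norm from $W^{1,3/2}$ to $L^{3/2}$. Apply their Riesz projections to the columns of $g_*$. After shrinking $\mathcal D$, this gives smooth matrices $\tilde g_n\to g_*$ in $L^6$, holomorphic in $\lambda$, whose columns are eigenfunctions with eigenvalues $-\kappa_n\to-\kappa$ and $\kappa_n'\to\kappa$. Put
\[
S_n=\tilde g_n\diag\big(e^{(\kappa_n-\kappa)y},e^{(\kappa-\kappa_n')y}\big)g_n^{-1}.
\]
Then $\tilde D_nS_n=S_nD_n$ as operators, and $S_n\to1$ in $L^2_{loc}(\R^2)$, uniformly on $\mathcal D$.

\emph{Step 2: The maximum principle.} Let $P_n,\tilde P_n$ be the transport matrices of $J_n,\tilde J_n$, and put
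\[
T_n=\tilde P_nP_n^{-1}\quad(\lambda\in\C^+),\qquad T_n'=\tilde P_nS_n(\x-tv)P_n^{-1}\quad(\lambda\in\mathcal D).
\]
The matrix $T_n'$ intertwines the two Lax pairs and is holomorphic in $\lambda$ at $t=0$. So it is holomorphic in $\lambda$ at all times.

Fix a ball $O\subset\R^3$. By \eqref{E:P} and the energy bound, $\log\|P_n^{\pm1}\|$ and $\log\|\tilde P_n^{\pm1}\|$ have norm at most $C\rho$ in $L^2(O)$. Consequently $T_n'-T_n\to0$ in measure, and $\log^+\|T_n'\|-\log\|T_n\|\to0$ in $L^1(O)$, uniformly on $\mathcal D$. The functions
\[
F_n(\lambda)=\int_O\log\|T_n\|\,dp
\]
satisfy $0\le F_n\le C\rho$. By comparison with $T_n'$, any weak limit of them is subharmonic off $Z$. Being bounded, it is subharmonic on $\C^+$, and it vanishes by \eqref{E:MP}.

Thus for almost every $p$, $\log^+\|T_n'(p,\cdot)\|\to0$ in $L^1(\mathcal D)$, and $\det T_n'(p,\cdot)\to1$ almost everywhere. These holomorphic maps form a normal family. Their limits are unitary, hence constant. So for all $\lambda,\lambda'\in\mathcal D$,
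\begin{equation}\label{E:const}
T_n(\cdot,\lambda)-T_n(\cdot,\lambda')\to0,\qquad\operatorname{dist}(T_n(\cdot,\lambda),SU(2))\to0
\end{equation}
locally in measure.

\emph{Step 3: The limit.} Let $\Phi$ be a smooth compactly supported map of $2\times2$ matrices which is the identity near $SU(2)$. By \eqref{E:R}, $(\partial_t+v(\lambda)\cdot\nabla)\Phi(T_n(\cdot,\lambda))$ is bounded in $L^\infty(\R;L^2)$. Three suitable values of $\lambda\in\mathcal D$ give three independent directions. So \eqref{E:const} and the Kolmogorov--Riesz criterion show that $T_n$ converges locally in measure to an $SU(2)$-valued map $T$, independent of $\lambda\in\mathcal D$, with $T|_{t=0}=1$.

In the transport equation for $\Phi(T_n)$, the weakly convergent coefficients are multiplied by bounded factors which converge in measure. We may therefore pass to the limit. With $a$ and $\tilde a$ belonging to $J_*$ and $\tilde J$, we get
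\[
\big(\partial_\xi-(\lambda+\bar\lambda)\partial_x+|\lambda|^2\partial_\eta\big)T=T(a_\xi-\bar\lambda a_x)-(\tilde a_\xi-\bar\lambda\tilde a_x)T,\qquad\lambda\in\mathcal D.
\]
The coefficient of $|\lambda|^2$ gives $\partial_\eta T=0$, so $T=1$. Then $\tilde a_\xi=a_\xi$, that is, $\partial_\xi(\tilde JJ_*^{-1})=0$. Hence $\tilde J=J_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cauchy}]
We use a classical argument for passing from weak to strong almost periodicity; compare \cite{AP}. By \eqref{E:boch}, $J_*(\cdot-t_n)\to J$ in $L^\infty(\R;L^2)$. Lower semicontinuity and Lemma \ref{L:energy} give
\[
E_0\le\liminf E(J_*(-t_n))\le E(J_*(0))\le E_0.
\]
So the weak convergence of $(J,\partial_tJ)(t_n)$ is strong. Since $(t_n)$ was arbitrary, the orbit is relatively compact in $H^1\times L^2$.

By Lemma \ref{L:L2}, $J$ is almost periodic in $L^2$. The derivative $\partial_tJ$ is almost periodic in $H^{-2}$, being a uniform limit of difference quotients. On the compact closure of the orbit, the norms of $L^2\times H^{-2}$ and $H^1\times L^2$ define the same uniform structure. The theorem follows.
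\end{proof}

We end with an example showing that Theorem \ref{T:cauchy} cannot hold for all smooth data; further homoclinic solutions are in \cite{DT04}. For maps independent of $y$, \eqref{E:Ward} is the wave map equation. On $\R^2/(2\pi\mathbb Z)^2$, the map
\[
J=\begin{pmatrix}\cos\phi&ie^{-ix}\sin\phi\\ie^{ix}\sin\phi&\cos\phi\end{pmatrix},\qquad\phi=\phi(t),
\]
is therefore a solution when $\phi''+\sin\phi\cos\phi=0$. The separatrix $\sin\phi=\tanh t$, $\cos\phi=1/\cosh t$ gives a nonconstant solution with limits as $t\to\pm\infty$. It is not almost periodic, although by Theorem \ref{T:cauchy} its datum is a $C^\infty$ limit of data of almost periodic solutions.

\end{document}
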